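# Holomorphic discs in Calabi–Yau manifolds and Kobayashi's vanishing conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in a compact Kähler manifold with nonnegative Ricci curvature, arbitrary finite jets at finitely many prescribed points of the unit disc can be interpolated by a holomorphic disc. In particular, the Kobayashi pseudodistance of every compact Calabi–Yau manifold vanishes identically, as conjectured by Kobayashi. So does the Kobayashi–Royden pseudometric. The proof rests on a Harnack inequality for the least weighted area of an interpolating disc, with constants independent of the target.

## 1. Introduction

Write $\Delta_R=\{z\in\mathbb C:|z|<R\}$ and $\Delta=\Delta_1$. Forstnerič and Winkelmann [FW] proved that every holomorphic disc $\Delta\to X$ in a connected complex manifold can be approximated by discs passing through a given countable set. Their construction does not control *where* in $\Delta$ the given points are attained. In general no control is possible, because discs are distance decreasing from the Poincaré distance to the Kobayashi pseudodistance $d_X$.

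Kobayashi conjectured that this obstruction vanishes on Calabi–Yau manifolds; see [Ko, KLV]. We prove the conjecture in all dimensions.

**Theorem A.** *Let $X$ be a connected compact Kähler manifold with $c_1(X)=0$ in $H^2(X,\mathbb R)$. Then $d_X\equiv0$, and the Kobayashi–Royden pseudometric vanishes on every tangent vector of $X$.*

This covers, for example, all smooth quintic threefolds and all compact hyperkähler manifolds.

We prove a stronger statement. Say that $X$ has the **disc interpolation property** if, for all distinct points $a_1,\dots,a_m\in\Delta$, all $k\ge0$ and all holomorphic germs $\psi_j:(\mathbb C,a_j)\to X$, there is a holomorphic map $f:\Delta\to X$ with the same $k$-jet as $\psi_j$ at $a_j$ for every $j$.

**Theorem B.** *Let $X$ be a connected complete Kähler manifold of dimension $n\geq 1$ with nonnegative Ricci curvature. If $X$ is noncompact, assume also that its holomorphic sectional curvature is bounded above and that it has a continuous plurisubharmonic exhaustion function.*

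1. *$X$ has the disc interpolation property.*
2. *For every $k$ there is an exponent $M=M(n,k)$ with the following property. Given a germ $\varphi:(\mathbb C,0)\to X$, there are holomorphic maps $f_R:\Delta_R\to X$, $R\ge1$, with the same $k$-jet as $\varphi$ at $0$ and*
$$\int_{\Delta_R}\log\frac R{|z|}\,|f_R'|^2\,dA=O(R^M).$$

**Corollary C.** *Let $X$ be a connected compact Kähler manifold with nef anticanonical bundle.*

1. *$X$ has the disc interpolation property.*
2. *For all $r\in(0,1)$ and $\varepsilon>0$ there is a holomorphic disc $f:\Delta\to X$ with dense image such that $f(\Delta_r)$ is $\varepsilon$-dense in $X$.*
3. *If $X\dashrightarrow Y$ is a dominant meromorphic map to a connected compact complex manifold, then $d_Y\equiv0$.*

### Previous results

Vanishing of $d_X$ is elementary for tori. Kamenova, Lu and Verbitsky [KLV] proved it for all K3 surfaces, and for hyperkähler manifolds under hypotheses on Lagrangian fibrations. Kamenova and Lehn [KL] covered all known deformation types of hyperkähler manifolds. Recently K3 surfaces [O1] and rationally connected projective manifolds [ADGWX] were shown to be Oka, which implies disc interpolation. These results use the special geometry of the classes concerned.

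For an arbitrary Calabi–Yau manifold, the strongest earlier results known to me are the following.

- OpenAI's proof of Kobayashi's canonical ampleness conjecture [O2], expounded by Iwai [I], gives one nonconstant entire curve.
- Zhang's refinement [Z] shows that the Kobayashi–Royden indicatrix is unbounded at every point.

These give degeneracy in some direction. Theorem A gives it in every direction and between every pair of points.

We do not prove that Calabi–Yau manifolds are Oka or contain dense entire curves. In particular, we do not claim that the maps $f_R$ converge.

### Method

The use of holomorphic frames normalized on the boundary circle in the second variation of a disc functional is due to Du, Guo and Xie [DGX] and to OpenAI [O2]. The Ricci curvature enters through the determinant of the frame. Proving boundary regularity by comparing an extremal disc with its restrictions also appears in [O2].

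Our new step is to move prescribed jets at a controlled cost. We minimize a weighted area $T$, allowing the interpolation points and their local coordinates to vary against a penalty of slope $L$.

- Reparametrization bounds the total area of the minimizer by $CL(1+T)$.
- The second variation bounds the frame from above. The determinant inequality then bounds it from below.
- With both bounds, the interpolation points and coordinates can be moved in any direction at cost at most $C\sqrt L\,(1+T)$ per unit distance.

For large $L$ the penalty outweighs this cost. The minimizer must therefore sit at the desired interpolation data.

## 2. Standard tools

Until §8, $X$ satisfies the hypotheses of Theorem B. The two extra hypotheses hold automatically when $X$ is compact.

We write $\partial=\partial/\partial z$, $\bar\partial=\partial/\partial\bar z$ and $f'=df(\partial/\partial z)$. The Hermitian product on $TX$ is linear in its first argument. Integrals over planar sets are taken with respect to Lebesgue measure, and $D(a,\delta)$ is the disc with centre $a$ and radius $\delta$.

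**(F1) Discs through points** [FW, Proposition 2]. Every finite subset of $X$ lies in the image of a holomorphic map $\Delta\to X$.

**(F2) Charts along a disc** [F, Theorem 1.2]. Let $f:\overline\Delta\to X$ be continuous, and holomorphic in $\Delta$. There are an open set $W\subset\mathbb C\times\mathbb C^n$ and a holomorphic map $\Phi:W\to X$ such that $(z,w)\mapsto(z,\Phi(z,w))$ maps $W$ biholomorphically onto a neighbourhood of the graph of $f$. Thus
$$f(z)=\Phi(z,u(z)),$$
where $u:\overline\Delta\to\mathbb C^n$ is continuous, and holomorphic in $\Delta$. (Apply the cited theorem to $\mathbb C\times X\to\mathbb C$. The vector bundle occurring there is trivial over a disc.)

**(F3) Matrix Fejér–Riesz theorem** [DR]. A Hermitian matrix trigonometric polynomial that is positive definite on $\partial\Delta$ equals $Q^*Q$ there, for a matrix polynomial $Q(z)$ invertible on $\overline\Delta$.

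**(F4) Small-area estimate.** There are constants $\hbar,C_0>0$ such that every holomorphic map $f:D(z,\delta)\to X$ with $\int|f'|^2<\hbar$ satisfies
$$|f'(z)|^2\le C_0\delta^{-2}\int_{D(z,\delta)}|f'|^2.$$
Indeed, the upper bound on holomorphic sectional curvature gives $\partial\bar\partial|f'|^2\ge-\kappa|f'|^4$ for a constant $\kappa$. The estimate is the standard mean value inequality for this differential inequality [MS, §4.3].

**(F5) Bishop's extension theorem** [B]. Let $Z$ be an analytic subset of a complex manifold. A pure-dimensional analytic subset of the complement of $Z$ that has locally finite volume near $Z$ has analytic closure.

## 3. A Harnack inequality

Fix $m,k\ge1$ and holomorphic germs $\varphi_1,\dots,\varphi_m:(\mathbb C,0)\to X$.

A **configuration** is a tuple $c=(c_1,\dots,c_m)$ of complex polynomials of degree at most $k$ such that the points $a_j=c_j(0)$ are distinct points of $\Delta$, and $c_j'(0)\ne0$ for all $j$. The set $\mathcal C$ of configurations is the complement of a complex hypersurface in $\Delta^m\times\mathbb C^{mk}$. It is therefore a connected open subset of $\mathbb C^{m(k+1)}$, on which we use the Euclidean norm.

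A holomorphic map $f:\Delta\to X$ **realizes** $c$ if $f\circ c_j$ and $\varphi_j$ have the same $k$-jet at $0$ for all $j$. Put
$$b_a(z)=\frac{z-a}{1-\bar az},\qquad g_c(z)=1-|z|^2+\sum_{j=1}^m\log\frac1{|b_{a_j}(z)|^2},$$
and define
$$T_c(f)=\int_\Delta g_c|f'|^2,\qquad \tau(c)=\inf\{T_c(f):f\text{ realizes }c\}\in[0,\infty].$$

**Lemma 1.** *There is a configuration $c$ with $\tau(c)<\infty$.*

*Proof.* Put $x_j=\varphi_j(0)$. By (F1) and a dilation, there is a map $f_0$, holomorphic near $\overline\Delta$, with $f_0(a_j)=x_j$ for some points $a_j\in\Delta$.

We precompose $f_0$ with finite Blaschke products, each time replacing the marked points by preimages. A product of degree $m$ unramified over the marked points allows us to make them distinct. Then, for each $j$ in turn, we use a product of degree $k+1$ totally ramified over $a_j$. We may thus assume that the $a_j$ are distinct and that $f_0$ has the $k$-jet of the constant map $x_j$ at $a_j$.

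Write $f_0=\Phi(z,u(z))$ as in (F2). For small $\varepsilon>0$, write $\varphi_j(\varepsilon(z-a_j))=\Phi(z,u_{j,\varepsilon}(z))$ near $a_j$. The $k$-jet of $u_{j,\varepsilon}-u$ at $a_j$ tends to zero with $\varepsilon$. Hermite interpolation gives vector polynomials $p_\varepsilon\to0$, of degree less than $m(k+1)$, with these jets. For small $\varepsilon$, the map $\Phi(z,u+p_\varepsilon)$ is holomorphic near $\overline\Delta$ and realizes $c_j(w)=a_j+w/\varepsilon$. ∎

The main estimate is the following.

**Proposition 2.** *Let $\mathcal B=\{c:|c-c_*|\le\rho\}$ be a closed ball contained in $\mathcal C$. There is a number $N$, depending only on $n,m,k$ and $\mathcal B$, such that*
$$1+\tau(c_*)\le\Big(\frac{\rho}{\rho-|c-c_*|}\Big)^N\big(1+\tau(c)\big)\qquad\text{whenever }|c-c_*|<\rho .$$

*Proof of Theorem B, assuming Proposition 2.* We may assume $k\geq1$. If $\tau(c)<\infty$ and $|c-c_*|<\operatorname{dist}(c_*,\partial\mathcal C)$, the proposition gives $\tau(c_*)<\infty$. So $\{\tau<\infty\}$ is open and closed in $\mathcal C$. By Lemma 1 it is all of $\mathcal C$. Taking $\varphi_j(w)=\psi_j(a_j+w)$ and $c_j(w)=a_j+w$ proves (1).

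For (2), take $m=1$, $c_*(w)=w$, $\rho=1/2$ and $c(w)=5w/4$. Let $t(R)$ be the value of $\tau(c_*)$ for the germ $\varphi(Rw)$. For the same germ, $\tau(c)=t(4R/5)$. Since $N$ does not depend on the germ,
$$1+t(R)\le2^N\big(1+t(4R/5)\big).$$
As $t(1)<\infty$, we get $t(R)=O(R^M)$ for $R=(5/4)^l$, $l\in\mathbb N$, where $M=N\log2/\log(5/4)$. Rescaling $\Delta$ to $\Delta_R$ gives the required maps for these radii. Restriction gives them for all $R\geq1$. ∎

Sections 4–7 prove Proposition 2.

## 4. An extremal pair

We may assume that $\tau$ is finite somewhere in the interior of $\mathcal B$. For $N\ge\rho$, consider
$$J(f,c)=\frac{1+T_c(f)}{(\rho-|c-c_*|)^N}$$
on the set of pairs such that $|c-c_*|<\rho$ and $f$ realizes $c$.

**Lemma 3.** *$J$ attains its infimum.*

*Proof.* Let $(f_\nu,c^\nu)$ be a minimizing sequence. The numbers $T_{c^\nu}(f_\nu)$ are bounded, and the $c^\nu$ stay in a compact subset of the interior of $\mathcal B$. After passing to a subsequence, $c^\nu\to c$, and the measures $|f_\nu'|^2dA$ converge weakly to a Radon measure $\mu$ on $\Delta$.

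The set $\Sigma=\{z:\mu(\{z\})\ge\hbar\}$ is locally finite in $\Delta$. By (F4), the functions $|f_\nu'|$ are locally uniformly bounded on $\Delta\setminus\Sigma$.

Let $a_j=c_j(0)$. For small $\delta$ and all sufficiently large $\nu$, we have $g_{c^\nu}\ge\log(1/\delta)$ on $D(a_j,\delta)$. Hence $\mu(\{a_j\})=0$, and $a_j\notin\Sigma$.

Now $f_\nu(c_1^\nu(0))=\varphi_1(0)$ is fixed, $\Delta\setminus\Sigma$ is connected, and $X$ is complete. By Arzelà–Ascoli, a subsequence converges locally uniformly on $\Delta\setminus\Sigma$ to a holomorphic map $f$. This map has the jets required by $c$. Fatou's lemma gives
$$T_c(f)\le\liminf T_{c^\nu}(f_\nu).$$

It remains to extend $f$ across each $p\in\Sigma$. Compose $f_\nu$ with the plurisubharmonic exhaustion and apply the maximum principle on a small disc about $p$. This shows that $f$ maps a punctured disc about $p$ into a compact set.

The graph of $f$ over this punctured disc has finite area. By (F5) its closure is an analytic curve. That curve has no component in $\{p\}\times X$, so it meets $\{p\}\times X$ in a discrete set. This intersection is the cluster set of $f$ at $p$, which is nonempty and connected. It is therefore a point, and Riemann's theorem extends $f$ holomorphically across $p$. ∎

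Fix a minimizer $(f,c)$. It suffices to show that $c=c_*$ when $N$ is large in terms of $n,m,k,\mathcal B$. Indeed, in that case $\inf J=(1+\tau(c_*))/\rho^N$, which gives Proposition 2.

**Suppose from now on that $c\ne c_*$.** Put
$$a_j=c_j(0),\qquad g=g_c,\qquad T=T_c(f),\qquad L=\frac N{\rho-|c-c_*|}\ge\frac N\rho\ge1 .$$
The function $\Psi(\tilde c)=-N\log(\rho-|\tilde c-c_*|)$ is smooth near $c$. Its gradient at $c$ has length $L$ and points away from $c_*$. Minimality and the inequality $\log x\le x-1$ give
$$T_{\tilde c}(\tilde f)-T\ \ge\ (1+T)\big(\Psi(c)-\Psi(\tilde c)\big)\tag{1}$$
whenever $\tilde f$ realizes a configuration $\tilde c$ in the interior of $\mathcal B$.

**Constants.** The letter $C$ denotes positive constants depending only on $n,m,k,\mathcal B$. In particular they are independent of $N$, $f$, $X$ and the germs $\varphi_j$. Constants implicit in $O(\cdot)$ may depend on all the data.

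We shall prove that $L\le C$.

## 5. Area and boundary regularity

**Lemma 4.** *The area $A=\int_\Delta|f'|^2$ satisfies*
$$A\le CL(1+T).\tag{2}$$
*Moreover $|f'(z)|=O((1-|z|)^{-1/2})$, and $f$ extends continuously to $\overline\Delta$.*

*Proof.* Fix $\zeta\in\partial\Delta$. The Koebe function $K(z)=z/(\zeta+z)^2$ is univalent on $\Delta$ and has starlike image. For $t>0$, the map
$$\sigma_t=K^{-1}(e^{-t}K)$$
is thus a univalent self-map of $\Delta$ fixing $0$. Its images exhaust $\Delta$ as $t\downarrow0$, and
$$\sigma_t^{-1}(z)=z+t\,z\,\frac{\zeta+z}{\zeta-z}+O(t^2)\tag{3}$$
locally uniformly in $\Delta$.

For small $t$, let $c^t_j$ be the Taylor polynomial of degree $k$ of $\sigma_t^{-1}\circ c_j$ at $0$. Then $f\circ\sigma_t$ realizes $c^t$, and $|c^t-c|\le Ct+O(t^2)$, with $C$ independent of $\zeta$. A change of variables gives
$$T-T_{c^t}(f\circ\sigma_t)=\int_\Delta\gamma_t|f'|^2,$$
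where $\gamma_t=g-g_{c^t}\circ\sigma_t^{-1}$ on $\sigma_t(\Delta)$ and $\gamma_t=g$ elsewhere. By (1), this integral is at most $CL(1+T)t+O(t^2)$.

By the Schwarz–Pick lemma, each logarithmic term of $g_{c^t}\circ\sigma_t^{-1}$ is at most the corresponding term of $g$. Hence, on $\sigma_t(\Delta)\setminus\{a_1,\dots,a_m\}$,
$$\gamma_t(z)\ge|\sigma_t^{-1}(z)|^2-|z|^2\ge0.$$
Thus $\gamma_t\ge0$ almost everywhere in $\Delta$. By (3),
$$\liminf_{t\downarrow0}\frac{\gamma_t(z)}t\ge2|z|^2P(z,\zeta),\qquad P(z,\zeta)=\frac{1-|z|^2}{|\zeta-z|^2}.$$
Fatou's lemma yields
$$\int_\Delta|z|^2P(z,\zeta)|f'|^2\le CL(1+T)\qquad(\zeta\in\partial\Delta).\tag{4}$$
Average (4) over $\zeta$ and add the inequality $\int(1-|z|^2)|f'|^2\le T$. This proves (2).

Next let $z=(1-2\delta)\zeta$ with $\delta>0$ small. On $D(z,\delta)$ we have $P(\cdot,\zeta)\ge1/(9\delta)$. So (4) gives $\int_{D(z,\delta)}|f'|^2=O(\delta)$, uniformly in $\zeta$. By (F4), $|f'(z)|^2=O(1/\delta)$.

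The resulting bound for $|f'|$ is integrable along radii. Since $X$ is complete, the maps $z\mapsto f(rz)$ converge uniformly on $\overline\Delta$ as $r\uparrow1$. ∎

## 6. A controlled holomorphic frame

By Lemma 4 we can apply (F2) and write $f(z)=\Phi(z,u(z))$. The graph of $f$ over $\overline\Delta$ is compact, so $|u'|=O(1+|f'|)$.

### Variation formulas

Consider a family
$$f_s(z)=\Phi\big(z,u(z)+p(z,s)\big),\tag{5}$$
where $p$ is holomorphic near $\overline\Delta\times\{0\}\subset\mathbb C^2$ and $p(z,0)=0$. Its variation field $\xi=\partial_sf_s|_{s=0}$ is a holomorphic section of $f^*TX$, continuous on $\overline\Delta$.

**Lemma 5.** *The function $s\mapsto T_c(f_s)$ is smooth near $0$. At $s=0$,*
$$\partial_sT_c(f_s)=-\int_\Delta\partial g\,\langle\xi,f'\rangle.\tag{6}$$
*If $\xi(a_j)=0$ for all $j$, then also*
$$\partial_s\partial_{\bar s}T_c(f_s)=\frac12\int_0^{2\pi}\Big(1+\sum_jP(a_j,e^{i\theta})\Big)|\xi(e^{i\theta})|^2d\theta-\int_\Delta|\xi|^2.\tag{7}$$

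*Proof.* The density $|f_s'|^2$ is a polynomial of degree at most two in $u',\overline{u'}$. Its coefficients are smooth functions of $(z,u(z),s)$. Each of its derivatives in $s,\bar s$ is therefore $O(1+|f'|^2)$, uniformly for small $s$. So we may differentiate under the integral sign.

The pull-back of the Kähler form by $(z,s)\mapsto f_s(z)$ has local potentials. Consequently, at $s=0$,
$$\partial_s|f_s'|^2=\partial\langle\xi,f'\rangle,\qquad \partial_s\partial_{\bar s}|f_s'|^2=\partial\bar\partial|\xi|^2.$$
Multiply by $g$, integrate by parts on $\Delta_r$, and let $r\uparrow1$.

On $|z|=r$ we have $g=O(1-r)$. Both $\langle\xi,f'\rangle$ and the gradient of $|\xi|^2$ are $O((1-r)^{-1/2})$ there. So the boundary terms containing the undifferentiated factor $g$ tend to zero. This proves (6). Formula (7) follows from Green's formula and the identities
$$\partial\bar\partial g=-1-\pi\sum_j\delta_{a_j},\qquad -\frac{\partial g}{\partial r}(e^{i\theta})=2+2\sum_jP(a_j,e^{i\theta}).\qquad∎$$

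### The frame

Let $\Phi_w(z):\mathbb C^n\to T_{f(z)}X$ be the derivative of $\Phi$ in $w$ at $(z,u(z))$. Define the Hermitian matrix $H(z)$ by $|\Phi_w(z)v|^2=v^*H(z)v$. It is continuous and positive definite on $\overline\Delta$.

Approximating $3H/4$ uniformly on $\partial\Delta$, choose a Hermitian trigonometric polynomial $H_0$ with $H/2\le H_0\le H$ there. Write $H_0=Q^*Q$ by (F3), and put $E=Q^{-1}$. This matrix is holomorphic near $\overline\Delta$.

The columns $e_1,\dots,e_n$ of $\Phi_wE$ form a holomorphic frame of $f^*TX$. Its Gram matrix $G=E^*HE$ satisfies
$$I\le G\le2I\quad\text{on }\partial\Delta.$$
Put
$$S=\operatorname{tr}G=\sum_i|e_i|^2,\qquad B=\prod_jb_{a_j}^{\,k+1}.$$

**Lemma 6.** *We have $\det G\ge1$ on $\Delta$, and*
$$\int_\Delta|B|^2S\le2\pi n(m+1).\tag{8}$$

*Proof.* The function $\det G$ is the squared norm of the nowhere vanishing holomorphic section $e_1\wedge\dots\wedge e_n$ of $f^*K_X^{-1}$. Therefore
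$$\partial\bar\partial\log\det G=-\operatorname{Ric}(f',\overline{f'})\le0.$$
The function $\log\det G$ is continuous on $\overline\Delta$ and nonnegative on the boundary. The minimum principle gives the first assertion.

Now take $p(z,s)$ in (5) to be $sB(z)$ times the $i$-th column of $E(z)$. Each $f_s$ realizes $c$, so $T_c(f_s)$ has a minimum at $s=0$. Hence the right side of (7) is nonnegative for $\xi=Be_i$. Sum over $i$, and use $|B|=1$ and $S\le2n$ on $\partial\Delta$. This gives (8). ∎

By compactness of $\mathcal B$, there is a number $\delta>0$, depending only on $\mathcal B$, with the following two properties.

- The discs $D(a_j,3\delta)$ are disjoint and contained in $\Delta_{1-3\delta}$.
- The branch of $c_j^{-1}$ taking $a_j$ to $0$ is holomorphic and bounded by $1$ on $D(a_j,3\delta)$.

Write
$$f'=\sum_ih_ie_i,$$
where $h=(h_1,\dots,h_n):\Delta\to\mathbb C^n$ is holomorphic.

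**Lemma 7.** *On $\Delta_{1-2\delta}$ we have $|h|\le C\sqrt T$.*

*Proof.* Since $\det G\ge1$, the smallest eigenvalue of $G$ is at least $S^{1-n}$. Thus
$$|h|^2\le|f'|^2S^{n-1}.$$
On the annulus $U=\{1-3\delta<|z|<1-\delta\}$, both $g$ and $|B|$ are at least $1/C$. Hence $\int_U|f'|^2\le CT$, and (8) gives $\int_US\le C$. By Hölder's inequality,
$$\int_U|h|^{2/n}\le\Big(\int_U|f'|^2\Big)^{1/n}\Big(\int_US\Big)^{(n-1)/n}\le CT^{1/n}.$$
The function $|h|^{2/n}$ is subharmonic. The mean value inequality gives the asserted bound on $|z|=1-2\delta$, and the maximum principle gives it inside. ∎

## 7. Moving the configuration

Let $v=(v_1,\dots,v_m)=(c_*-c)/|c_*-c|$ and $c(s)=c+sv$. The marked points of $c(s)$ are $a_j+sv_j(0)$.

**Lemma 8.** *There is a family of the form (5) such that $f_s$ realizes $c(s)$ for small $s$ and, along real values of $s$,*
$$\left|\frac d{ds}\Big|_{s=0}T_{c(s)}(f_s)\right|\le CT+C\sqrt{TA}.\tag{9}$$

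*Proof.* **Step 1: the variation field.** Near $(z,s)=(a_j,0)$, put $\chi_{j,s}=c_j\circ(c_j+sv_j)^{-1}$. A disc realizes $c(s)$ if, for each $j$, it has the same $k$-jet as $f\circ\chi_{j,s}$ at $a_j+sv_j(0)$. We have
$$\chi_{j,s}(z)=z+sV_j(z)+O(s^2),\qquad V_j=-v_j\circ c_j^{-1}.$$
The function $V_j$ is holomorphic and bounded by $C$ on $D(a_j,3\delta)$, and
$$V_j(a_j)=-v_j(0).\tag{10}$$

Let $q$ be the $\mathbb C^n$-valued polynomial of degree less than $m(k+2)$ with the same $(k+1)$-jet as $V_jh$ at $a_j$, for each $j$. We match one more derivative than the constraints require, in order to absorb the poles of $\partial g$. Lemma 7, the Cauchy estimates and the Schwarz lemma give
$$|q|\le C\sqrt T\ \text{ on }\Delta,\qquad |q-V_jh|\le C\sqrt T\,|z-a_j|^{k+2}\ \text{ on }D(a_j,\delta).\tag{11}$$

**Step 2: the family.** Near $(a_j,0)$ write $f(\chi_{j,s}(z))=\Phi(z,u_{j,s}(z))$. Since $f'=\Phi_wEh$, we have $u_{j,s}=u+sV_jEh+O(s^2)$. Hence
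$$u_{j,s}-u-sEq=sE(V_jh-q)+O(s^2).$$
By (11), the $k$-jet of this holomorphic function at $a_j+sv_j(0)$ is $O(s^2)$.

Let $r(\cdot,s)$ be the vector polynomial of degree less than $m(k+1)$ with these $m$ jets. Its coefficients are holomorphic in $s$ and are $O(s^2)$. With $p=sEq+r$, the map $f_s$ in (5) realizes $c(s)$. Its variation field is
$$\xi=\sum_iq_ie_i.$$

**Step 3: the derivative.** Let $s$ be real, and put $\dot g=\frac d{ds}|_{s=0}\,g_{c(s)}$. The difference quotients of $g_{c(s)}$ converge to $\dot g$ in $L^1$ near the marked points, because $\log|z|\in W^{1,1}_{\rm loc}$. They converge uniformly on the rest of $\overline\Delta$. Also $|f_s'|^2\to|f'|^2$ locally uniformly and, since $A<\infty$, in $L^1(\Delta)$. Together with (6), this gives
$$\frac d{ds}\Big|_{s=0}T_{c(s)}(f_s)=\int_\Delta\Theta,\qquad \Theta=\dot g\,|f'|^2-2\operatorname{Re}\big(\partial g\,\langle\xi,f'\rangle\big).$$
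We claim that, away from the marked points,
$$|\Theta|\le Cg|f'|^2+C\sqrt T\,|B|\sqrt S\,|f'|.\tag{12}$$

*Outside the discs $D(a_j,\delta)$*, the function $g_c(z)$ is smooth in $(c,z)$ up to the unit circle, and it vanishes on that circle for every $c$. Thus
$$|\dot g|\le C(1-|z|^2)\le Cg,\qquad |\partial g|\le C,\qquad |B|\ge1/C$$
in this region. By (11), $|\xi|\le C\sqrt T\sqrt S$. This proves (12) there.

*On $D(a_j,\delta)$*, write $\xi=V_jf'+\eta$, where $\eta=\sum_i(q_i-V_jh_i)e_i$. Then
$$\Theta=\big(\dot g-2\operatorname{Re}(V_j\,\partial g)\big)|f'|^2-2\operatorname{Re}\big(\partial g\,\langle\eta,f'\rangle\big).$$
Up to terms bounded by $C$, the functions $\partial g$ and $\dot g$ equal
$$-\frac1{z-a_j}\qquad\text{and}\qquad2\operatorname{Re}\frac{v_j(0)}{z-a_j},$$
respectively. So, up to such terms, the coefficient of $|f'|^2$ is
$$2\operatorname{Re}\frac{v_j(0)+V_j(z)}{z-a_j}.$$
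The pole cancels by (10). The coefficient is therefore bounded by $C$, and hence by $Cg$, since $g\ge\delta$ on this disc.

For the remaining term, (11) gives
$$|\partial g|\,|\eta|\le C\sqrt T\,|z-a_j|^{k+1}\sqrt S\le C\sqrt T\,|B|\sqrt S.$$
This completes the proof of (12).

Finally, integrate (12) and use Cauchy–Schwarz and (8):
$$\int_\Delta|\Theta|\le CT+C\sqrt T\Big(\int_\Delta|B|^2S\Big)^{1/2}\sqrt A\le CT+C\sqrt{TA}.\qquad∎$$

*End of the proof of Proposition 2.* For $s>0$ we have $\Psi(c)-\Psi(c(s))=Ls+O(s^2)$. By (1), the derivative in (9) is at least $L(1+T)$. Combining (9) with (2), and using $L\ge1$, we obtain
$$L(1+T)\le CT+C\sqrt{TA}\le C_1\sqrt L\,(1+T),$$
where $C_1$ depends only on $n,m,k,\mathcal B$. Thus $N/\rho\le L\le C_1^2$.

For $N>\rho\max(1,C_1^2)$ this is a contradiction. Every minimizer then has $c=c_*$. This proves Proposition 2, and with it Theorem B. ∎

## 8. Proofs of Theorem A and Corollary C

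*Proof of Theorem A.* By Yau's theorem [Y], $X$ has a Ricci-flat Kähler metric. By Theorem B it has the disc interpolation property.

Given $x,y\in X$ and $0<\varepsilon<1$, there is a disc with $f(0)=x$ and $f(\varepsilon)=y$. So $d_X(x,y)\le d_\Delta(0,\varepsilon)$, which tends to zero with $\varepsilon$.

Given $v\in T_xX$ and $R>0$, there is a disc with $f(0)=x$ and $f'(0)=Rv$. So the Kobayashi–Royden length of $v$ is at most $1/R$, and hence is zero. ∎

*Proof of Corollary C.* (1) We use two further results.

- A compact Kähler manifold with nef anticanonical bundle admits a locally constant fibration $\pi:X\to Y_0$. The base is compact Kähler with $c_1(Y_0)=0$, and the fibre $F$ is a rationally connected projective manifold. This is due to Cao and Höring [CH] in the projective case and to Matsumura, Wang, Wu and Zhang [MWWZ] in general.
- Maps $\mathbb P^1\to F$ interpolate arbitrary finite jets at finitely many prescribed points. This is weak approximation at places of good reduction [HT], applied to the product family $\mathbb P^1\times F\to\mathbb P^1$.

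Given germs $\psi_j$ in $X$, Theorem B provides a disc $f_0:\Delta\to Y_0$ with the $k$-jets of the germs $\pi\circ\psi_j$. The pull-back of the fibration by $f_0$ is isomorphic to $\Delta\times F$, because $\Delta$ is simply connected. The given jets become jets of sections of this product. They can be interpolated by the second result.

(2) By (1), there is a disc that maps finitely many points of $\Delta_{r/2}$ onto a finite $\varepsilon/2$-dense subset of $X$. By [FW, Theorem 1], it can be approximated within $\varepsilon/2$ at those points by a disc with dense image.

(3) Let $\alpha:X\dashrightarrow Y$ be the given map, and let $x,x'$ be points at which it is holomorphic. For any $\varepsilon\in(0,1)$, take a disc $f$ with $f(0)=x$ and $f(\varepsilon)=x'$. Its image is not contained in the indeterminacy set of $\alpha$. So $\alpha\circ f$ is a meromorphic map from $\Delta$ to $Y$, and is therefore holomorphic. Letting $\varepsilon\to0$ gives $d_Y(\alpha(x),\alpha(x'))=0$. Such pairs are dense in $Y\times Y$, and $d_Y$ is continuous. ∎
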